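\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\CMSO}{\textup{CMSO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\occ}{occ}

\begin{document}

\title{Monadic Second-Order Logic with Counting on Bounded Tree-Width:\\
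\emph{Approximate} Hanf Normal Forms Exist\\ and Can Be Tested in Constant Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study monadic second-order logic with modulo counting ($\CMSO$) on finite relational structures of bounded tree-width.

We show that this logic becomes local once we allow $\eps n$ tuples of an $n$-element structure to be changed. Up to this error, every sentence can be replaced by one that only mentions the residue of $n$ modulo a constant and the occurrence of finitely many local configurations. If the degree is bounded as well, it can be replaced by a numerical condition on the number of realisations of finitely many types, and this condition does not depend on $\eps$. This has the following consequences for property testing:
\begin{itemize}
\item On structures of bounded tree-width, every $\CMSO$-property is testable in constant time with one-sided error. No bound on the degree is needed. This answers a question of Adler and Harwath, who obtained polylogarithmic time and two-sided error for bounded tree-width \emph{and} bounded degree.
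\item For bounded tree-width and bounded degree, time polynomial in $1/\eps$ suffices.
\item A minor-closed class of graphs admits one-sided constant-time testers for all $\CMSO$-properties if, and only if, it has bounded tree-width.
\end{itemize}
\end{abstract}

\section{Introduction}

An algorithm that runs in constant time sees very little of its input. It can sample a few elements and look around them, so it cannot decide whether a graph is connected or Hamiltonian. Property testing therefore asks for less: the algorithm has to accept the inputs that have the property, and to reject those that are far from having it \cite{GR02}. By Courcelle's theorem \cite{Cou90}, every property definable in monadic second-order logic with modulo counting ($\CMSO$) can be decided in linear time on structures of bounded tree-width. It is natural to ask whether all these properties can be \emph{tested} in constant time.

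Adler and Harwath \cite{AH18} proved that, if both the tree-width and the degree are bounded, every $\CMSO$-property can be tested with constantly many queries in polylogarithmic time. Their testers build on the work of Newman and Sohler \cite{NS13} and have two-sided error. They left open whether the running time can be made constant. Adler and Fahey \cite{AF23} achieved constant time in a different model, in which the distance to a property also allows elements to be inserted and deleted. In the standard model, Adler and Stimpson \cite{AS26} recently achieved it for graphs whose connected components have bounded size.

Some restriction on the input is necessary, since there are first-order properties of bounded-degree graphs that cannot be tested with constantly many queries \cite{AKP}. Without a degree bound, some restriction on the property is necessary too, even on forests \cite{KY14}. In that setting, testers with constantly many queries are known for subgraph-freeness and for monotone properties on proper minor-closed classes \cite{CS19,EN22}. These results do not cover properties such as Hamiltonicity or the existence of a perfect matching.

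Our approach has a parallel in the work of Kuske and Schweikardt \cite{KS17} on first-order logic with counting. They show that, on structures of bounded degree, a sentence of this logic amounts to an arithmetical condition on how often each neighbourhood type is realised. An algorithm can then count the types first and evaluate the condition afterwards, without consulting the structure again. This is a good plan for a tester, because types can be sampled. It cannot be carried out literally for $\CMSO$, as the neighbourhood types of a graph do not even determine whether it is connected.

The main result of this paper is an analogous normal form, with two differences. We replace neighbourhoods of fixed radius by small \emph{fragments} with a marked boundary, and we replace equivalence by equivalence up to $\eps n$ changes. Every $\CMSO$-sentence has such an \emph{approximate Hanf normal form} on structures of bounded tree-width. Moreover, a structure that is far from satisfying the sentence violates the normal form in linearly many places, unless its size already excludes it. We derive three results:
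\begin{itemize}
\item Every $\CMSO$-property is testable in constant time on structures of bounded tree-width. This settles the question of \cite{AH18}, and goes beyond it in two ways: the degree is unrestricted, and the error is one-sided.
\item On structures of tree-width at most $k$ and bounded degree, there is a one-sided tester with running time $O(\eps^{-2k-O(1)})$. This can be seen as a counterpart for structures of the theorem of Alon, Krivelevich, Newman, and Szegedy on regular languages \cite{AKNS}.
\item Among the minor-closed classes of graphs, those of bounded tree-width are the only ones on which all $\CMSO$-properties have one-sided constant-time testers.
\end{itemize}

Several tools in the proofs are due to others. Our fragments are a variant of the marked graphs of Goldreich and Ron \cite{GR11}. Shrinking a structure while keeping its type is the protrusion replacement of parameterised complexity \cite{BFL16,FLMS12}. The passage to bounded tree-depth, followed by a well-quasi-ordering argument, is how Esperet and Norin \cite{EN22} treat monotone properties. Our analysis of random exploration adapts arguments for subgraph-freeness by Czumaj and Sohler \cite{CS19}; see also \cite{HKMPV}. The step that connects these tools is Lemma~\ref{lem:repair}. It says that if most of a structure fits into \emph{some} model of the right size modulo a constant, however large, then the structure is close to a model of \emph{exactly} its own size.

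Section~\ref{sec:prelim} fixes the logic and the model of computation. Section~\ref{sec:hnf} introduces the normal form and states the main technical result, Theorem~\ref{thm:main}, which is proved in Section~\ref{sec:construction}. The testers are given in Section~\ref{sec:applications}, and the lower bound in Section~\ref{sec:lower}.

\section{Monadic second-order logic with counting and property testing}\label{sec:prelim}

Let $[n]=\{1,\dots,n\}$. Throughout, $\sigma$ is a finite signature of relation symbols of positive arity, and $k\ge1$ is an integer. Structures are finite $\sigma$-structures $\A,\B,\dots$ with possibly empty universes $A,B,\dots$. A \emph{fact} of $\A$ is an expression $R(\bar a)$ with $\bar a\in R^{\A}$. Two distinct elements are adjacent in the \emph{Gaifman graph} $G_\A$ if some fact contains both. Degrees, connectivity, and tree-width refer to $G_\A$. For $W\subseteq A$, we write $N(W)$ for the set of elements outside $W$ that have a neighbour in $W$.

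Let $\T_k$ be the class of structures of tree-width at most $k$. Graphs of tree-width at most $k$ are $k$-degenerate. Hence, for $\A\in\T_k$ and $S\subseteq A$,
\begin{equation}\label{eq:sparse}
S\text{ spans at most }k|S|\text{ edges of }G_\A\text{ and at most }\kappa|S|\text{ facts of }\A,
\end{equation}
where $\kappa\ge1$ depends only on $\sigma$ and $k$.

A structure has \emph{tree-depth} at most $h$ if there is a rooted forest on its universe, with depths in $[h]$, such that of any two adjacent elements one is an ancestor of the other. In this case, every path has fewer than $2^h$ elements, and every connected set contains an element that is an ancestor of all its other elements. We use the following known result.

\begin{theorem}[\cite{DS20}]\label{thm:fragile}
For all $k,a\ge1$ there is an $h$ such that every graph $G$ of tree-width at most $k$ admits a random set $X$ of vertices with the following properties: $G-X$ always has tree-depth at most $h$, and $\Pr[v\in X]\le1/a$ for every vertex $v$.
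\end{theorem}

The logic $\CMSO$ extends first-order logic by quantification over sets of elements and sets of facts, and by atomic formulas $|X|\equiv i\pmod m$.

\begin{definition}[$\CMSO$-property]
A \emph{$\CMSO$-property of tree-width $k$} is a class of the form $P=\{\A\in\T_k:\A\models\varphi\}$, for a $\CMSO$-sentence $\varphi$.
\end{definition}

Since $\T_k$ is characterised by finitely many forbidden minors of the Gaifman graph \cite{RS04}, such a class $P$ is itself definable in $\CMSO$. Membership in $P$ can be decided in linear time \cite{Cou90,Bod96}.

For structures $\A,\B$ with the same universe, $\dist(\A,\B)$ is the number of facts that belong to exactly one of them. We let $\dist(\A,P)$ be the minimum of $\dist(\A,\B)$ over all $\B\in P$ with universe $A$, and $\infty$ if there is no such $\B$. The structure $\A$ is \emph{$\eps$-far} from $P$ if $\dist(\A,P)>\eps|A|$. We always assume $0<\eps\le1$.

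\begin{definition}[Tester]
An \emph{$\eps$-tester for $P$ on a class $\C$} is a randomised algorithm that receives $n$ and has oracle access to a structure $\A\in\C$ with universe $[n]$. It may ask for the degree of an element, for the $i$-th neighbour of an element (the neighbours are listed in an arbitrary fixed order), and whether a given fact holds. With probability at least $2/3$, it has to accept if $\A\in P$ and to reject if $\A$ is $\eps$-far from $P$. It has \emph{one-sided error} if it never rejects a member of $P$.
\end{definition}

We use the uniform cost measure. Arithmetic on numbers of $O(\log n)$ bits, including remainders, and drawing a uniform element of $[m]$ for $m\le n$ take constant time. Some access to remainders is unavoidable, since $\CMSO$ can say that $n$ is even. On structures of bounded degree, each of our queries can be simulated by constantly many queries of the model in \cite{AH18}, and the two notions of being far differ by a constant factor in $\eps$.

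\begin{example}
Connectivity, Hamiltonicity, $3$-colourability, and the existence of a perfect matching give $\CMSO$-properties of graphs of tree-width $k$. A degree bound, or membership in a minor-closed class, can be made part of $\varphi$. So our results also apply when the nearby member of $P$ is required to lie in such a class.
\end{example}

\section{Approximate Hanf Normal Form}\label{sec:hnf}

From now on, $P$ is a fixed $\CMSO$-property of tree-width $k$.

\subsubsection*{Fragments and occurrences}

A \emph{fragment} $F$ is a structure together with a set of \emph{inner} elements, such that every fact contains an inner element. The remaining elements form the \emph{boundary} of $F$. For $W\subseteq A$, the fragment $\A\fr W$ has universe $W\cup N(W)$ and inner elements $W$, and it consists of all facts of $\A$ that contain an element of $W$.

An \emph{occurrence} in $\B$ of a fragment $F$ with inner set $W$ is an injective map $f$ from the universe of $F$ to $B$ that maps the facts of $F$ \emph{onto} the set of all facts of $\B$ containing an element of $f(W)$. Thus, $F$ describes the surroundings of its inner elements completely, while boundary elements may take part in further facts. If $\A\fr W$ occurs in $\B$, then so does $\A\fr{W'}$ for every $W'\subseteq W$. Occurrences are \emph{separated} if their images are pairwise disjoint.

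\subsubsection*{Replacement and types}

A \emph{$b$-fragment} is a fragment whose boundary has $b$ elements and is linearly ordered. For a structure $\B$ and a tuple $\bar c$ of $b$ distinct elements, $F\oplus(\B,\bar c)$ is obtained from the disjoint union of $F$ and $\B$ by identifying the boundary with $\bar c$. For $b$-fragments $F$ and $F'$, write $F\sim F'$ if
\[
F\oplus(\B,\bar c)\in P\iff F'\oplus(\B,\bar c)\in P\qquad\text{for all }(\B,\bar c).
\]

\begin{theorem}[\cite{Cou90}, see also \cite{CE12}]\label{thm:index}
For every $b$, the relation $\sim$ has finitely many classes of $b$-fragments.
\end{theorem}

To \emph{replace} an occurrence of $F$ by $F'$ means to delete its inner elements, with their facts, and to attach a fresh copy of $F'$ to its boundary. If $F\sim F'$, this preserves membership in $P$. Elements outside the image of the occurrence keep exactly the facts they had.

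Let $M\ge1$; its value will be fixed in Lemma~\ref{lem:pump}. The \emph{type} of a $b$-fragment consists of its $\sim$-class and its number of inner elements modulo $M$. For a residue $\rho$ modulo $M$, let
\[
P_\rho=\{\B\in P:|B|\equiv\rho\bmod M\},\qquad\text{and let}\qquad\Lambda=\{\rho:P_\rho\ne\emptyset\}.
\]
Replacing an occurrence by a fragment of the same type preserves membership in $P_\rho$. A fragment is \emph{$\rho$-forbidden} if it occurs in no member of $P_\rho$.

\subsection{Hanf normal form for first-order logic with counting}

The following two results are the background of this paper. We do not use them in the proofs.

\begin{theorem}[\cite{KS17,AH18}]\label{thm:known}\
\begin{enumerate}[(a)]
\item For every sentence $\varphi$ of first-order logic with counting and numerical predicates, and every $d$, there are a radius $r$ and a first-order arithmetical formula $\Psi$, using the same predicates, with the following property. A structure of degree at most $d$ satisfies $\varphi$ if, and only if, the tuple of the numbers of realisations of the $r$-neighbourhood types satisfies $\Psi$.
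\item On structures of bounded degree and bounded tree-width, every $\CMSO$-property has, for every $\eps$, an $\eps$-tester with constant query complexity and polylogarithmic running time.
\end{enumerate}
\end{theorem}

\subsection{Approximate Hanf normal form for $\CMSO$}

For a fragment $F$, let $\occ_F$ be a first-order sentence saying that $F$ occurs. A \emph{Hanf sentence} is a Boolean combination of sentences $\occ_F$ and of congruences $|A|\equiv\rho\bmod M$. It is an \emph{$\eps$-approximate Hanf normal form} of $P$ if it holds in all members of $P$ and fails in all sufficiently large $\A\in\T_k$ that are $\eps$-far from $P$.

For bounded degree we can be closer to Theorem~\ref{thm:known}(a). Fix a degree bound $d$ and let $\ell=2k+2$. A \emph{piece} of $\A$ is a non-empty connected set $Y\subseteq A$ with $|N(Y)|\le\ell$. Its \emph{interior} $Y^\circ$ consists of the elements of $Y$ that have no neighbour outside $Y$. The universe of $\A\fr{Y^\circ}$ is contained in $Y$. If $\A$ has degree at most $d$, then the boundary of this fragment has at most $\ell d$ elements. The \emph{type of $Y$} is the type of $\A\fr{Y^\circ}$, where the boundary is ordered by a fixed order on $A$.

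Let $\Theta$ be the finite set of types of $b$-fragments with $b\le\ell d$. A tuple $\mathbf m\in\N^\Theta$ is \emph{$\rho$-realisable} if some member of $P_\rho$ contains separated occurrences of fragments among which, for every $\tau\in\Theta$, exactly $\mathbf m(\tau)$ have type $\tau$. Realisability is the numerical condition that plays the role of $\Psi$. For $\Theta'\subseteq\Theta$, let $\mathbf 1_{\Theta'}\in\N^\Theta$ be its characteristic tuple.

\begin{theorem}\label{thm:main}
There is an $M\ge1$ for which the following hold.
\begin{enumerate}[(a)]
\item For every $\eps$ there are $n_0,h\in\N$, $\gamma>0$, and finite sets $\F_\rho$ of $\rho$-forbidden fragments $(\rho\in\Lambda)$ with the following property. Let $\A\in\T_k$ be $\eps$-far from $P$, with $n\ge n_0$ elements and $\rho:=n\bmod M\in\Lambda$. Then there are $F\in\F_\rho$ and $W_0\subseteq A$ such that $\A\fr{W_0}$ has tree-depth at most $h$ and $W_0$ contains at least $\gamma n$ pairwise disjoint sets $V$ with $\A\fr V\cong F$.

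In particular,
\[
\bigvee_{\rho\in\Lambda}\Big(|A|\equiv\rho\bmod M\ \wedge\bigwedge_{F\in\F_\rho}\neg\occ_F\Big)
\]
is an $\eps$-approximate Hanf normal form of $P$.
\item For every $d$ there are $T,c_1\ge1$ such that the following holds for every $\eps$, with $s=\lceil c_1/\eps\rceil$. Let $\A\in\T_k$ have degree at most $d$ and $n\ge s^2$ elements, and let it be $\eps$-far from $P$. Then there are a family $\mathcal Y$ of pairwise disjoint pieces, each of size at most $s$, and a set $\Theta'\subseteq\Theta$ such that
\begin{itemize}
\item for each $\tau\in\Theta'$, the members of $\mathcal Y$ of type $\tau$ cover at least $n/s$ elements, and
\item the tuple $T\cdot\mathbf 1_{\Theta'}$ is not $(n\bmod M)$-realisable.
\end{itemize}
\end{enumerate}
\end{theorem}

\section{Construction of approximate Hanf normal forms}\label{sec:construction}

We start with two standard ways of cutting a graph along a tree decomposition (cf.\ \cite{BFL16,FLMS12}).

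\begin{lemma}\label{lem:cut}
Let $G$ be a graph of tree-width at most $k$ with $n$ vertices.
\begin{enumerate}[(a)]
\item For every vertex set $U$ there is a set $U'\supseteq U$ with $|U'|\le2(k+1)(|U|+1)$ such that the vertices outside $U'$ can be partitioned into at most $4(|U|+1)$ sets $Z$, each with $N(Z)\subseteq U'$ and $|N(Z)|\le\ell$.
\item For every integer $s\in[n]$ there is a set $U$ with $|U|\le4(k+1)^2n/s$ such that every component $Y$ of $G-U$ satisfies $|Y|\le s$ and $|N(Y)|\le\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a rooted tree decomposition of width at most $k$ in which every node has at most two children.

(a) Mark the root and, for every $u\in U$, one node whose bag contains $u$. Then close the marked set under lowest common ancestors. At most $2(|U|+1)$ nodes are now marked. Let $U'$ be the union of their bags. Deleting the marked nodes leaves at most $4(|U|+1)$ subtrees. Each of them is adjacent to one marked node above it and, by the closure, to at most one below it. For each subtree, let $Z$ consist of the vertices outside $U'$ that appear in its bags. These sets partition the vertices outside $U'$, and $N(Z)$ lies in the at most two adjacent marked bags.

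(b) As long as possible, choose a lowest node whose subtree contains more than $s$ vertices that have not yet been discarded. Add its bag to a set $U_0$ and discard these vertices. There are at most $n/s$ such steps, and all components of $G-U_0$ have at most $s$ vertices. Now apply (a) to $U_0$. The resulting set has at most $2(k+1)((k+1)n/s+1)\le4(k+1)^2n/s$ vertices, and every component of its complement lies in one of the sets $Z$.
\end{proof}

The next lemma enlarges a model by a local operation. It also determines $M$.

\begin{lemma}\label{lem:pump}
There are $M,z\ge1$ with the following property. For every $\B\in P$ with $|B|\ge z$ and every $j\in\N$, there is a set $Z\subseteq B$ with $|Z\cup N(Z)|\le z$ such that replacing $\B\fr Z$ by a suitable fragment yields a member of $P$ with $|B|+jM$ elements.
\end{lemma}

\begin{proof}
Let $I$ be the total number of $\sim$-classes of $b$-fragments with $b\le k+1$. Put $M=(2^{I+2})!$ and $z=2^{I+2}+k+1$.

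Take a rooted tree decomposition of $\B$ of width at most $k$ in which every node has at most two children and is the topmost node of at most one element. This can be arranged by duplicating nodes and then dropping elements one at a time. For a node $t$, let $Z_t$ be the set of elements whose topmost node lies in the subtree of $t$. Then $N(Z_t)$ is contained in the bag of $t$.

Walk from the root to a leaf, always choosing a child with largest $Z_t$. The number $|Z_t|+1$ starts at $|B|+1$, ends at a value at most $2$, and at most halves in each step. So for every $i\in[I+1]$ we pass a node with $2^i\le|Z_t|+1<2^{i+1}$. Two of these nodes give sets $Z\subsetneq Z'$ with $|Z'|<2^{I+2}$ and $\B\fr Z\sim\B\fr{Z'}$, for arbitrarily fixed orders of the boundaries.

Replace $\B\fr Z$ by a copy of $\B\fr{Z'}$. The result is in $P$ and has $e=|Z'|-|Z|$ more elements. As $Z\subseteq Z'$, the new copy contains an occurrence of $\B\fr Z$ whose inner elements are all new. We can therefore repeat the replacement there. Since $e$ divides $M$, we are done after $jM/e$ steps.
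\end{proof}

Conversely, a model can be shrunk around a given fragment. The size of what remains outside the fragment depends only on its boundary.

\begin{lemma}\label{lem:complete}
There is a $c_0\ge1$ with the following property. If $\A\fr W$ is not $\rho$-forbidden, then it occurs in a member of $P_\rho$ with at most $|W|+c_0(|N(W)|+1)$ elements.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:index}, there is an $r$ such that every type of $b$-fragments with $b\le\ell$ contains a fragment with at most $r$ inner elements. Let $\A\fr W$ occur in $\B\in P_\rho$, and identify it with its image. Apply Lemma~\ref{lem:cut}(a) to $G_\B-W$ and $U=N(W)$. The resulting sets $Z$ have no neighbours in $W$ or in one another. For each of them in turn, replace $\B\fr Z$ by a fragment of the same type with at most $r$ inner elements. This preserves both membership in $P_\rho$ and the occurrence of $\A\fr W$. So $c_0=2(k+1)+4r$ works.
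\end{proof}

Together, the two lemmas turn an occurrence in an arbitrary model into a small set of changes.

\begin{lemma}\label{lem:repair}
There is a $c\ge1$ with the following property. Let $\A\in\T_k$ have $n$ elements, let $\rho=n\bmod M$, and let $1\le u\le n/c$. Suppose that $W\subseteq A$ satisfies
\begin{enumerate}[(i)]
\item $|A\setminus W|\le u$,
\item every component of $G_\A[W]$ has at most $u$ elements, and
\item $\A\fr W$ is not $\rho$-forbidden.
\end{enumerate}
Then $\dist(\A,P)\le cu$.
\end{lemma}

\begin{proof}
Let $c=2\kappa(2c_0+1+z)$. Remove components of $G_\A[W]$ from $W$, one at a time, until the remaining set $W'$ has at most $n-2c_0u$ elements. By (i) and (ii),
\[
|W'|\ \ge\ n-(2c_0+1)u\ \ge\ z .
\]
Since we removed whole components, $N(W')\subseteq A\setminus W$, and hence $|N(W')|+1\le2u$. By (iii), the fragment $\A\fr{W'}$ is not $\rho$-forbidden. By Lemma~\ref{lem:complete}, it occurs in some $\B\in P_\rho$ with
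\[
z\ \le\ |B|\ \le\ |W'|+2c_0u\ \le\ n .
\]
Identify $\A\fr{W'}$ with its image in $\B$.

As $M$ divides $n-|B|$, Lemma~\ref{lem:pump} yields $\B'\in P$ with exactly $n$ elements, obtained by replacing a fragment $\B\fr Z$ with at most $z$ elements. Rename the elements of $\B'$ so that its universe becomes $A$, keeping the names of the elements in $(W'\cup N(W'))\setminus Z$. Let $W''$ be the set of elements of $W'$ outside $\B\fr Z$. Every element of $W''$ lies in exactly the same facts in $\A$ and in $\B'$. So all facts on which the two structures differ lie within $A\setminus W''$, which has at most $(2c_0+1)u+z$ elements. Both structures belong to $\T_k$, and \eqref{eq:sparse} gives
\[
\dist(\A,\B')\ \le\ 2\kappa\big((2c_0+1)u+z\big)\ \le\ cu.\qedhere
\]
\end{proof}

For fragments $F$ and $F'$, write $F\preceq F'$ if $F\cong F'\fr V$ for some set $V$ of inner elements of $F'$. Let $\mathcal K(h,D)$ be the class of fragments of tree-depth at most $h$ in which every inner element has degree at most $D$ and no boundary element is isolated. The next lemma is a variant of a theorem of Ding \cite{Din92}.

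\begin{lemma}\label{lem:wqo}
Up to isomorphism, every subclass of $\mathcal K(h,D)$ has only finitely many $\preceq$-minimal members.
\end{lemma}

\begin{proof}
For $F\in\mathcal K(h,D)$, fix a forest witnessing its tree-depth. The elements of any fact lie on one branch. Label each element $a$ with the following data:
\begin{itemize}
\item whether $a$ is inner and, if so, the number of facts containing $a$;
\item the set of facts whose deepest element is $a$, with every element replaced by its depth.
\end{itemize}
The number of possible labels is bounded in terms of $h$, $D$, and $\sigma$. By Higman's lemma and induction on $h$, such labelled forests are well-quasi-ordered by injective maps that preserve roots, parents, and labels.

Let $g$ be such a map from the forest of $F$ to that of $F'$. It sends facts to facts and inner elements to inner elements. For inner $a$, the elements $a$ and $g(a)$ lie in equally many facts, so every fact containing $g(a)$ is an image. Since $F$ has no isolated boundary elements, $F\preceq F'$ follows. Hence $\preceq$ is a well-quasi-order on $\mathcal K(h,D)$.
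\end{proof}

We can now prove the main theorem, with $M$ from Lemma~\ref{lem:pump} and $c$ from Lemma~\ref{lem:repair}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\delta=\eps/c$, $D=\lceil8k/\delta\rceil$, and $a=\lceil4(2k+1)/\delta\rceil$. Take $h$ from Theorem~\ref{thm:fragile}, and let $n_0=\lceil(D+1)^{2^h}/\delta\rceil$. For $\rho\in\Lambda$, let $\F_\rho$ be a set of representatives of the $\preceq$-minimal $\rho$-forbidden fragments in $\mathcal K(h,D)$. It is finite by Lemma~\ref{lem:wqo}. Its members are non-empty because $P_\rho\ne\emptyset$. Let $r\ge1$ bound both the size of the sets $\F_\rho$ and the number of elements of their members.

Let $\A$ be as in the statement. By \eqref{eq:sparse}, the degrees in $\A$ sum to at most $2kn$. So at most $\delta n/4$ elements have degree greater than $D$. For the random set $X$ of Theorem~\ref{thm:fragile}, the expected size of $X\cup N(X)$ is at most $(2k+1)n/a\le\delta n/4$. Fix an outcome $X$ with $|X\cup N(X)|\le\delta n/4$. Let $W_0$ be the set of elements of degree at most $D$ outside $X\cup N(X)$. Then $|A\setminus W_0|\le\delta n/2$. The fragment $\A\fr{W_0}$ avoids $X$, so it belongs to $\mathcal K(h,D)$. Every component of $G_\A[W_0]$ has at most $(D+1)^{2^h}\le\delta n$ elements.

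Choose a maximal family of pairwise disjoint sets $V_1,\dots,V_m\subseteq W_0$ such that each $\A\fr{V_i}$ is isomorphic to a member of $\F_\rho$. Let $W=W_0\setminus\bigcup_iV_i$. If $\A\fr W$ were $\rho$-forbidden, it would lie $\preceq$-above a member of $\F_\rho$, and we could extend the family. So $\A\fr W$ is not $\rho$-forbidden.

If $|\bigcup_iV_i|\le\delta n/2$, then Lemma~\ref{lem:repair} with $u=\delta n$ gives $\dist(\A,P)\le\eps n$, a contradiction. Hence $m\ge\delta n/(2r)$, and some $F\in\F_\rho$ accounts for at least $\gamma n$ of the sets $V_i$, where $\gamma=\delta/(2r^2)$.

Finally, the displayed Hanf sentence holds in every member of $P$ by the definition of forbidden fragments. We have just shown that it fails in all large structures that are $\eps$-far from $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
For each $\rho$, the set of $\rho$-realisable tuples is closed downwards. By Dickson's lemma, its complement has finitely many minimal elements. Let $T\ge1$ bound all entries of these minimal tuples, for all $\rho$. Then
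\begin{equation}\label{eq:threshold}
\text{if }\mathbf m\text{ is not }\rho\text{-realisable and has support }\Theta',\text{ then }T\cdot\mathbf 1_{\Theta'}\text{ is not }\rho\text{-realisable.}
\end{equation}
Let $c_2=4(d+1)(k+1)^2+|\Theta|$ and $c_1=c\,c_2$.

Let $\A$ be as in the statement and $\rho=n\bmod M$. Take $U$ from Lemma~\ref{lem:cut}(b), and let $\mathcal Y$ be the family of components of $G_\A-U$. These are pieces of size at most $s$. Let $\Theta'$ be the set of types whose pieces in $\mathcal Y$ cover at least $n/s$ elements. Let $Y_1,\dots,Y_m$ be the members of $\mathcal Y$ with type in $\Theta'$, let $\mathbf m$ count them by type, and let $W=\bigcup_iY_i^\circ$.

An element outside $W$ lies in $U\cup N(U)$ or in a member of $\mathcal Y$ whose type is not in $\Theta'$. Hence
\[
|A\setminus W|\ \le\ (d+1)|U|+|\Theta|\,n/s\ \le\ c_2n/s\ =:\ u .
\]
The components of $G_\A[W]$ have at most $s\le u$ elements, and $cu\le\eps n\le n$. Since $\A$ is $\eps$-far from $P$, Lemma~\ref{lem:repair} shows that $\A\fr W$ is $\rho$-forbidden.

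Suppose that $\mathbf m$ is $\rho$-realisable, as witnessed by separated occurrences in some $\B\in P_\rho$. Replace them, one after another, by the fragments $\A\fr{Y_i^\circ}$ of the corresponding types. The result is in $P_\rho$, and it contains an occurrence of the disjoint union of these fragments. But this disjoint union is $\A\fr W$, a contradiction. So $\mathbf m$ is not $\rho$-realisable, and \eqref{eq:threshold} completes the proof.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Constant-time testing without a degree bound}

Theorem~\ref{thm:main}(a) provides many occurrences of a forbidden fragment. It is not obvious that a tester can find one. Boundary elements may have huge degree, so a random step from such an element will usually leave the occurrence from which we came. We show that parts of different occurrences can be assembled into a new one.

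An \emph{$(m,r)$-exploration} of $\A$ starts by discovering $m$ independent, uniformly random elements. It then runs for $r$ rounds. In each round, every non-isolated element discovered so far reveals a uniformly random neighbour, independently of everything else. At most $m2^r$ elements are discovered.

\begin{lemma}\label{lem:explore}
For every non-empty fragment $F$ with $m$ elements, every $h$, and every $\gamma>0$, there are $r\in\N$ and $\beta>0$ with the following property. Let $\A\in\T_k$ have $n$ elements, let $\A\fr{W_0}$ have tree-depth at most $h$, and let $W_0$ contain at least $\gamma n$ pairwise disjoint sets $V$ with $\A\fr V\cong F$. Then, with probability at least $\beta$, an $(m,r)$-exploration discovers all elements of an occurrence of $F$.
\end{lemma}

\begin{proof}
Let $S$ be the universe of $F$. Let $\Gamma$ be the graph on $S$ that consists of those edges of the Gaifman graph of $F$ that have an inner endpoint. Since $F\cong\A\fr V$, every component of $\Gamma$ contains an inner element. Fix a forest witnessing the tree-depth of $\A\fr{W_0}$. We start with one occurrence of $F$ for each of the given sets $V$, and thin out this family in three steps.

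First, colour the elements of $A$ independently and uniformly with colours from $S$. Keep the occurrences $f$ in which $f(x)$ has colour $x$ for all $x\in S$. Some colouring keeps at least an $m^{-m}$ fraction, and we fix it.

Second, by the pigeonhole principle, we can keep an $h^{-m}$ fraction of these for which the depth of $f(x)$ is a number $\dep(x)$ that does not depend on $f$. At least $\gamma_1n$ occurrences remain, where $\gamma_1=\gamma(mh)^{-m}$.

Third, let $\eta=\gamma_1/(4k)$. As long as some element $v$ lies in the image of at least one, but fewer than $\eta\deg(v)$, of the remaining occurrences, discard those occurrences. Each $v$ is treated at most once, so at most $2k\eta n=\gamma_1n/2$ occurrences are lost. Call the final family $\Oc$. It has at least $\gamma_1n/2$ members.

Let $xy$ be an edge of $\Gamma$, let $f\in\Oc$, and let $v=f(x)$. We claim that
\begin{equation}\label{eq:move}
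\big|\{f'(y):f'\in\Oc,\ f'(x)=v\}\big|\ \ge\ \eta\deg(v).
\end{equation}
At least $\eta\deg(v)$ members $f'$ of $\Oc$ have $v$ in their image, and the colouring forces $f'(x)=v$ for each of them. If $y$ is inner, their values $f'(y)$ are pairwise distinct. Otherwise $x$ is inner, so there is only one such $f'$, and $\eta\deg(v)\le1$. This proves \eqref{eq:move}.

Suppose that $v$ has been discovered. A \emph{move} from $v$ towards $y$ consists of waiting for one round. It \emph{succeeds} if the neighbour revealed by $v$ belongs to the set in \eqref{eq:move}. Whatever happened before, this has probability at least $\eta$.

Call a non-empty set $Y\subseteq S$ \emph{low} if it is connected in $\Gamma$ and every element of $N_\Gamma(Y)$ has smaller depth than every element of $Y$. A low set has a unique element $x$ of least depth. For all $f\in\Oc$ and $y\in Y$, the element $f(x)$ equals $f(y)$ or is one of its ancestors. It follows that, for $w\in N_\Gamma(Y)$, the element $f(w)$ is the ancestor of $f(x)$ at depth $\dep(w)$. Therefore,
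\begin{equation}\label{eq:agree}
\text{if }f,f'\in\Oc\text{ agree on }x,\text{ then they agree on }N_\Gamma(Y).
\end{equation}

\begin{claim}
Let $Y$ be low, and suppose that $f(y)$ has been discovered for some $f\in\Oc$ and $y\in Y$. There is an adaptive sequence of moves, of length bounded in terms of $m$, whose success leads to the discovery of the image of a map $g\colon Y\cup N_\Gamma(Y)\to A$ such that
\begin{enumerate}[(i)]
\item $g$ agrees with $f$ on $N_\Gamma(Y)$,
\item for every $w$ in its domain, $g(w)=f'(w)$ for some $f'\in\Oc$, and
\item $g$ maps every edge of $\Gamma$ with an endpoint in $Y$ to an edge of $G_\A$.
\end{enumerate}
\end{claim}

We prove the claim by induction on $|Y|$. Let $x$ be the element of least depth in $Y$, and let $Y_1,\dots,Y_j$ be the components of $\Gamma[Y\setminus\{x\}]$. They are low, and $x\in N_\Gamma(Y_i)\subseteq\{x\}\cup N_\Gamma(Y)$.

If $y\ne x$, apply the induction hypothesis to the set $Y_i$ that contains $y$. By (i), this discovers $f(x)$. So in either case we know $f(x)$.

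For each neighbour $w\in N_\Gamma(Y)$ of $x$, move from $f(x)$ towards $w$. By \eqref{eq:agree}, this discovers $f(w)$. Next, for each $i$, move from $f(x)$ towards a neighbour $y_i\in Y_i$ of $x$. This discovers $f_i(y_i)$ for some $f_i\in\Oc$ with $f_i(x)=f(x)$. The induction hypothesis for $Y_i$ and $f_i$ yields a map $g_i$. By (i) and \eqref{eq:agree}, it agrees with $f$ on $N_\Gamma(Y_i)$.

Let $g$ be $f$ on $\{x\}\cup N_\Gamma(Y)$, and $g_i$ on $Y_i$. Then (i)--(iii) hold. All values of $g$ have been discovered, because every element of $N_\Gamma(Y)$ is adjacent to $x$ or to some $Y_i$. The recursion has depth at most $m$, and each call makes at most $m$ moves and $m$ recursive calls. This proves the claim.

\medskip
Every component $Y$ of $\Gamma$ is low and contains an inner element $y$. A uniformly random element of $A$ has the form $f(y)$, for some $f\in\Oc$, with probability at least $\gamma_1/2$. Use one starting element for each component, and apply the claim to the components in turn. Let $r$ bound the total number of moves. With probability at least $\beta=(\gamma_1/2)^m\eta^r$, we discover the image of a map $g\colon S\to A$ that satisfies (ii) and maps all edges of $\Gamma$ to edges of $G_\A$.

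It remains to check that $g$ is an occurrence. By (ii), $g(w)$ has colour $w$, so $g$ is injective. Let $x$ be inner, and choose $f'\in\Oc$ with $g(x)=f'(x)$. The neighbours of $g(x)$ in $G_\A$ are exactly the elements $f'(w)$ for the neighbours $w$ of $x$. For each such $w$, the element $g(w)$ is a neighbour of $g(x)$ of colour $w$, and so $g(w)=f'(w)$. Thus $g$ agrees with the occurrence $f'$ on $x$ and all its neighbours. Hence it maps the facts containing $x$ onto the facts containing $g(x)$.
\end{proof}

\begin{theorem}\label{thm:tester}
For every $\CMSO$-property $P$ of tree-width $k$ and every $\eps$, there is an $\eps$-tester for $P$ on $\T_k$ that has one-sided error and runs in constant time.
\end{theorem}

\begin{proof}
Take $M,n_0,h,\gamma$, and the sets $\F_\rho$ from Theorem~\ref{thm:main}(a). Let $D$ bound the degrees of the inner elements of all these fragments. The tester proceeds as follows.
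\begin{enumerate}[(1)]
\item If $n<n_0$, it reads $\A$ and answers correctly. Otherwise it computes $\rho=n\bmod M$, and rejects if $\rho\notin\Lambda$.
\item For each $F\in\F_\rho$, it performs $\lceil2/\beta\rceil$ independent explorations with the parameters of Lemma~\ref{lem:explore}.
\item Let $W$ be the set of discovered elements of degree at most $D$. The tester reads $\A\fr W$. It rejects if $\A\fr V$ is isomorphic to a member of $\F_\rho$ for some $V\subseteq W$, and accepts otherwise.
\end{enumerate}
All steps take constant time. A member of $P$ contains no $\rho$-forbidden fragment, so it is never rejected. Suppose that $\A$ is $\eps$-far from $P$ and that step (2) is reached. By Theorem~\ref{thm:main}(a) and Lemma~\ref{lem:explore}, an occurrence of some $F\in\F_\rho$ is discovered with probability at least $1-e^{-2}>2/3$. Its inner elements belong to $W$, so the tester rejects.
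\end{proof}

\subsection{Polynomial dependence on $1/\eps$ for bounded degree}

\begin{theorem}\label{thm:poly}
For every $\CMSO$-property $P$ of tree-width $k$ and every $d$, there is an algorithm which, given $\eps$, is an $\eps$-tester for $P$ on the structures in $\T_k$ of degree at most $d$. It has one-sided error and runs in time $O(\eps^{-2k-O(1)})$. The term $O(1)$ in the exponent is an absolute constant.
\end{theorem}

\begin{proof}
Take $M,T,c_1$, and $s=\lceil c_1/\eps\rceil$ from Theorem~\ref{thm:main}(b). We need two subroutines.

The first lists all pieces of size at most $s$ that contain a given element $v$, by the usual branching (cf.\ \cite{FV12}). It keeps a connected set $Y$, initially $\{v\}$, and a set $Q$, initially empty. It takes the least element of $N(Y)\setminus Q$ and branches on whether to add it to $Y$ or to $Q$, subject to $|Y|\le s$ and $|Q|\le\ell$. It outputs $Y$ when $N(Y)=Q$. A node of the search tree is determined by its depth and by the positions of the at most $\ell$ additions to $Q$. So there are at most $(s+\ell+1)^{\ell+1}$ nodes.

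The second computes the type of a piece. For every two distinct $\sim$-classes of $b$-fragments with $b\le\ell d$, fix one pair $(\B,\bar c)$ that distinguishes them. The class of a fragment $F$ is then determined by constantly many tests of the form $F\oplus(\B,\bar c)\in P$, each taking linear time.

Now we describe the tester. If $n<2T|\Theta|s^3$, it reads $\A$ and decides membership in $P$ in time $O(s^3)$. Otherwise, it makes $T$ \emph{attempts} for every $\tau\in\Theta$. In an attempt, it samples $\lceil2s\ln(3T|\Theta|)\rceil$ elements and lists the pieces of size at most $s$ that contain one of them. If some listed piece has type $\tau$ and is disjoint from all pieces chosen so far, it chooses one such piece. Let $\mathbf m\in\{0,\dots,T\}^\Theta$ count the chosen pieces by type. The tester accepts if, and only if, $\mathbf m$ is $(n\bmod M)$-realisable. This is a lookup in a finite table that does not depend on $\eps$. The total time is $O(s^{2k+O(1)})$.

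If $\A\in P$, then $\A$ itself shows that $\mathbf m$ is realisable, so the tester accepts.

Suppose that $\A$ is $\eps$-far from $P$, and take $\mathcal Y$ and $\Theta'$ from Theorem~\ref{thm:main}(b). Consider an attempt for some $\tau\in\Theta'$. The pieces chosen earlier cover at most $T|\Theta|s$ elements. The members of $\mathcal Y$ that meet them therefore cover at most $T|\Theta|s^2\le n/(2s)$ elements. So each sampled element lies, with probability at least $1/(2s)$, in a member of $\mathcal Y$ that has type $\tau$ and is disjoint from all earlier choices. The attempt thus fails to choose a piece with probability at most $1/(3T|\Theta|)$. With probability at least $2/3$, all attempts for the types in $\Theta'$ succeed. Then $\mathbf m\ge T\cdot\mathbf 1_{\Theta'}$, so $\mathbf m$ is not realisable and the tester rejects.
\end{proof}

\begin{remark}
Both theorems concern a fixed property, as does the question in \cite{AH18}. The testers contain finite tables, and we make no claim about computing these from $\varphi$. In Theorem~\ref{thm:tester}, the dependence on $\eps$ comes from Lemma~\ref{lem:wqo} and is not explicit. We do not know whether it can be made polynomial without a degree bound.
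\end{remark}

\section{The lower bound}\label{sec:lower}

This section shows that Theorem~\ref{thm:tester} does not extend to planar graphs, even of bounded degree. We view graphs as structures with one symmetric, irreflexive binary relation.

Let $Q_m$ be the grid with vertex set $[m]^2$. Obtain $Q_m^+$ by adding the edges $\{(i,j),(i+1,j+1)\}$ for all $1\le j\le i<m$. Both graphs are planar and have degree at most $6$. Let $\Pi$ be the class of graphs isomorphic to some $Q_m^+$.

The class $\Pi$ is definable in $\CMSO$. Indeed, one can guess a set of edges and a colouring of the vertices, and state that these edges form a square grid in which $(i,j)$ has colour $(i\bmod3,\,j\bmod3)$; see \cite[Section~5.2]{CE12}. The horizontal and vertical successor relations are then definable. So is the set $\{(i,j):j\le i\}$, which is the closure of the corner $(1,1)$ under diagonal and horizontal steps. It remains to state that the other edges are exactly the diagonals starting in this set.

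\begin{theorem}\label{thm:lower}
On planar graphs of degree at most $6$, the property $\Pi$ has no $\frac14$-tester with one-sided error and constant query complexity.
\end{theorem}

\begin{proof}
Suppose that there is such a tester making at most $q$ queries, and let $m$ be large. Every member of $\Pi$ with $n=m^2$ vertices has $m(m-1)/2$ more edges than $Q_m$. So $Q_m$ is $\frac14$-far from $\Pi$.

Name the vertices of $Q_m$ by a uniformly random bijection with $[n]$, and list the neighbours of each vertex in a fixed order of the four directions. Let $S$ be the set of vertices named in the queries or answers of a run, so $|S|\le2q$. Given the positions of all names seen so far, a new name in a query has a uniformly random position among the remaining ones. Every vertex of $S$ is within distance $q$ of a vertex that was introduced in this way. Hence, with probability $1-O(q^2/m)$, the set $S\cup N(S)$ avoids the border of the grid. The tester rejects with probability at least $2/3$. So there are a naming and a rejecting run of positive probability in which $S\cup N(S)$ avoids the border.

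The set $S\cup N(S)$ has at most $10q$ vertices. Translate the components of the subgraph it induces to pairwise distant positions in the region $1<i<j<m$ of $Q_m^+$, which meets no diagonal edge. Give the translated vertices their old names and neighbour orders, and complete the naming arbitrarily. All queries of the run receive the same answers as before. So the tester rejects a member of $\Pi$ with positive probability, a contradiction.
\end{proof}

\begin{corollary}
For a minor-closed class $\C$ of graphs, the following are equivalent.
\begin{enumerate}[(1)]
\item $\C$ has bounded tree-width.
\item For every $\CMSO$-sentence $\varphi$ and every $\eps$, the class of models of $\varphi$ in $\C$ has an $\eps$-tester on $\C$ with one-sided error and constant running time.
\end{enumerate}
\end{corollary}

\begin{proof}
The class $\C$ is defined by finitely many forbidden minors \cite{RS04}, and hence by a $\CMSO$-sentence. So (1) implies (2) by Theorem~\ref{thm:tester}. If $\C$ has unbounded tree-width, then it contains all planar graphs \cite{RS86}, and (2) fails by Theorem~\ref{thm:lower}.
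\end{proof}

\end{document}
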